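\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\kb}{\overline k}
\newcommand{\xx}{\mathbf x}
\newcommand{\yy}{\mathbf y}
\newcommand{\zz}{\mathbf z}
\newcommand{\ww}{\mathbf w}
\newcommand{\pr}{\mathsf{pr}}

\begin{document}

\title[Optimal Subspace Theorem]{Optimal Subspace Theorem for Quadratic Points\\ and Points with Normal Field of Definition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a number field. We study how closely points of $\PP^n$ of degree at most $\delta$ over $k$ can approach a finite family of hyperplanes, once finitely many further hyperplanes are discarded. For points whose field of definition is normal over $k$, hence for all quadratic points, we show that the optimal exponent is $\delta(n+1)$. This is a sharp common extension of Wirsing's theorem for such points and of Schmidt's Subspace Theorem. For arbitrary points of degree at most $\delta$ we obtain the exponent $2\delta n$, which is less than twice the optimal one. The proofs examine the limiting logarithmic errors of a sequence that would beat these bounds.
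\end{abstract}

\maketitle
\tableofcontents

\section*{List of Symbols}

\noindent{\bf Points and Heights:}\smallskip\\
\begin{tabular}{p{2.4cm}l}
$k$, $S$ & a number field and a finite set of its places\\
$k(P)$, $h(P)$ & field of definition and absolute logarithmic height of $P$\\
$\lambda_{F,v}$, $m_S$ & local and global proximity functions\\
$c(\delta,n)$ & optimal exponent for points of degree at most $\delta$ in $\PP^n$
\end{tabular}

\smallskip
\noindent{\bf Forms and Filtrations:}\smallskip\\
\begin{tabular}{p{2.4cm}l}
$V$ & linear forms in $n+1$ variables with coefficients in $k$\\
$R_u$, $H(u)$ & part of degree $u$ of a graded ring $R$, and its dimension\\
$W^{\chi\geq t}$ & subspace of $W$ on which the filtration $\chi$ is at least $t$\\
$\deg(W,\chi)$ & sum of the values of $\chi$ on an adapted basis of $W$\\
$\chi_{v,g}$, $\ell_{v,g}$, $\ell^\pr_v$ & logarithmic error functions, and the projected one
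\end{tabular}

\section{Introduction}

Roth's theorem has two classical extensions. One keeps the projective line and lets the approximant run over algebraic numbers of degree at most $\delta$. The optimal exponent then goes from $2$ to $2\delta$, a result that bears the name of Wirsing \cite{Wir} and whose final form is due to Schmidt \cite{Sch70} and to Ru and Wong \cite{RW}. The other keeps the approximants rational and replaces the line by $\PP^n$. This is Schmidt's Subspace Theorem \cite{Sch72}, in which the optimal exponent is $n+1$ and finitely many hyperplanes must be discarded.

Combining the two has proved harder. Schlickewei \cite{Schl} conjectured that a Subspace Theorem holds for points of degree at most $\delta$, with an exponent depending only on $\delta$ and $n$. Levin \cite{Lev} proved this by working on symmetric powers, with exponents that grow like $(\delta n)^2$. For quadratic points and lines in general position in the plane, he obtained the sharp exponent $8$ off a finite set, and the exponent $15/2$ off finitely many lines. For later work on the underlying inequalities and their application to this question, see \cite{HL,Zhao}. As far as we know, the optimal exponent off finitely many hyperplanes was not known for any pair $\delta\geq2$, $n\geq2$.

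The present paper finds it for quadratic points in every dimension. More generally, we prove that \emph{for points of $\PP^n$ whose field of definition is normal of degree at most $\delta$, the Subspace Theorem holds with exponent $\delta(n+1)$, and with no smaller one}. In the plane, $15/2$ thus becomes $6$. Without normality we obtain the exponent $2\delta n$. This fixes the order of magnitude for all $\delta$ and $n$, but we do not determine the exact exponent for non-normal fields when $\delta\geq3$ and $n\geq2$.

Our argument has a parallel in the work of Baratchart, Stahl and Yattselev \cite{BSY} on rational approximation of multi-valued functions. They start from a sequence with a prescribed rate of convergence, form its limiting logarithmic error on the Riemann surface of the function, and project that error to the plane. Almost every point of the resulting cut is seen from at most two sides. The projection therefore costs at most a factor $2$, and this factor is exactly the one in the optimal rate. Here the sheets are the conjugates of the approximating point, and the limiting errors are filtrations on spaces of forms. Two-sidedness survives as the fact that two filtrations, unlike three, can always be diagonalized together. Adding errors two at a time gives a lower bound for their mean on any variety. We then project, and show that this costs no more than the number of sheets, which is $2$ for quadratic points. That count is exact only if all sheets carry equally distributed errors. We arrange this by replacing the point with the tensor product of its conjugates, which is where normality is used.

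Several ingredients are known. The arithmetic input is the absolute Subspace Theorem of Evertse and Schlickewei \cite{ES}. The lemma on two filtrations was brought into the subject by Corvaja and Zannier \cite{CZ}. Lemma~\ref{lem:prod} is a form of the tensor product theorem of Faltings and W\"ustholz \cite{FW} and Totaro \cite{Tot}. We prove it by a random version of the perceptron argument; see \cite{Cor} for a related approach. Lemmas~\ref{lem:BM} and~\ref{lem:tail} follow Okounkov's method, as developed in \cite{KK,BC}.

\section{Preliminaries and Main Results}

\subsection{Heights and Proximity Functions}

Let $k$ be a number field and $S$ a finite set of its places. For a place $v$ of $k$ above $p\leq\infty$, we fix an extension $|\cdot|_v$ to $\kb$ of the absolute value of $k$ that restricts to $|\cdot|_p^{[k_v:\Q_p]/[k:\Q]}$ on $\Q$. We write $\|\cdot\|_v$ for the maximum norm. Let $P\in\PP^n(\kb)$, $n\geq1$, have degree $d=[k(P):k]$ and coordinates $\xx\in k(P)^{n+1}$. Denote the conjugates over $k$ by $P_1,\ldots,P_d$ and $\xx_1,\ldots,\xx_d$. For a form $F$ of degree $u$ over $k$, put
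\[
h(P):=\frac1d\sum_{v}\sum_{j=1}^d\log\|\xx_j\|_v,\qquad
\lambda_{F,v}(P):=\log\frac{\|\xx\|_v^u}{|F(\xx)|_v}.
\]
There are constants $C_v$, depending on $F$ and almost all zero, such that $\lambda_{F,v}\geq-C_v$. If $F(P)\neq0$, the product formula gives
\begin{equation}\label{fmt}
\frac1d\sum_v\sum_{j=1}^d\lambda_{F,v}(P_j)=u\,h(P).
\end{equation}
We denote by $m_S(F,P)$ the part of this sum with $v\in S$. Let $V$ be the space of linear forms in $n+1$ variables over $k$. For a finite set $\LL\subset V\setminus\{0\}$, set
\[
m_S(\LL,P):=\frac1d\sum_{v\in S}\sum_{j=1}^d\max_B\sum_{L\in B}\lambda_{L,v}(P_j),
\]
where $B$ runs over the linearly independent subsets of $\LL$. If $\LL$ is in general position, meaning that any $n+1$ or fewer of its members are independent, then $m_S(\LL,P)=\sum_{L\in\LL}m_S(L,P)+O(1)$. The quantities $h$ and $m_S$ do not change when $k$ is replaced by a finite extension and $S$ by the set of places above it.

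Let $c(\delta,n)$ be the infimum of the numbers $c$ such that, for all $k$, $S$ and $\LL$, the points of degree at most $\delta$ with $m_S(\LL,P)>c\,h(P)$ lie in finitely many hyperplanes. The classical results are $c(1,n)=n+1$ and $c(\delta,1)=2\delta$.

\subsection{Points with Normal Field of Definition}

\begin{theorem}\label{thm:1}
Let $\delta\geq1$ be an integer and $\epsilon>0$. The points $P\in\PP^n(\kb)$ for which $k(P)/k$ is normal of degree at most $\delta$ and
\begin{equation}\label{main}
m_S(\LL,P)>\big(\delta(n+1)+\epsilon\big)h(P)
\end{equation}
lie in finitely many hyperplanes. If $k$ contains the $\delta$-th roots of unity, there exist $S$ and a family $\LL$ in general position for which $\delta(n+1)$ cannot be replaced by a smaller number.
\end{theorem}

Quadratic extensions are normal, so we get the following.

\begin{corollary}\label{cor:1}
For every $n\geq1$ one has $c(2,n)=2(n+1)$. The exponent stays the same if only families in general position are allowed.
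\end{corollary}

\begin{remark}
\emph{For families in general position, Vojta's conjecture on algebraic points predicts the exponent $2\delta+n-1$ once an exceptional set of arbitrary degree is removed, see \cite{Lev}. This is compatible with Theorem~\ref{thm:1}, because our extremal points lie on a rational normal curve.}
\end{remark}

As in the case $\delta=1$ treated by Evertse and Ferretti \cite{EF08}, one can pass to hypersurfaces.

\begin{corollary}\label{cor:2}
Let $X\subset\PP^M$ be a geometrically irreducible projective variety over $k$ of dimension $n\geq1$. Let $F_1,\ldots,F_q$, $q>n$, be forms over $k$, any $n+1$ of which have no common zero on $X$. Given $\epsilon>0$, one has
\[
\sum_{i=1}^q\frac{m_S(F_i,P)}{\deg F_i}\leq\big(\delta(n+1)+\epsilon\big)h(P)
\]
for all $P\in X(\kb)$ outside a proper Zariski closed subset such that $k(P)/k$ is normal of degree at most $\delta$.
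\end{corollary}

In particular, a set of quadratic $S$-integral points on the complement of $2n+3$ such hypersurfaces is never Zariski dense in $X$.

\subsection{Points of Arbitrary Bounded Degree}

\begin{theorem}\label{thm:2}
For all $\delta\geq1$ and $n\geq1$ one has
\[
\delta(n+1)\leq c(\delta,n)\leq2\delta n.
\]
\end{theorem}

The two bounds agree when $n=1$. We expect the lower one to be the true value in general, but we do not prove it.

\section{Proof of Theorem~\ref{thm:1}}

We use the language of filtrations, which is set out in Appendix~\ref{app}.

\subsection{Optimality of the Exponent}\label{ssec:opt}

Suppose that $k$ contains the $\delta$-th roots of unity, and let $S$ consist of the places above $2$ and $\infty$. For $\nu\geq1$, choose $\xi_\nu$ with
\[
\xi_\nu^\delta=\frac{2^{\nu+\delta}-1}{2^\nu-1},\qquad\text{so that}\qquad
\xi_\nu^\delta-2^\delta=\frac{2^\delta-1}{2^\nu-1},\quad
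\xi_\nu^\delta-1=\frac{2^\nu(2^\delta-1)}{2^\nu-1}.
\]
The extension $k(\xi_\nu)/k$ is cyclic of degree at most $\delta$. The points $P_\nu:=(1:\xi_\nu:\cdots:\xi_\nu^n)$ satisfy $h(P_\nu)=(n\nu/\delta)\log2+O(1)$, and a hyperplane contains at most $n$ of them.

Let $A$ be the set of $2\delta$ roots of $(T^\delta-1)(T^\delta-2^\delta)$, and identify $V$ with the polynomials in $T$ of degree at most $n$. For $a\in A$ and $1\leq i\leq n$, choose $L_{a,i}\in V$ divisible by $(T-a)^i$. A general such choice is in general position. Indeed, take $n+1$ pairs $(a,i)$, and let $i_1>\cdots>i_{r_a}$ be the indices that occur with $a$. Since $i_t\leq n+1-t$, the choice $L_{a,i_t}=(T-a)^{n+1-t}$ is allowed. Up to constants, these are the derivatives of $(T-a)^n$ in $a$ of orders less than $r_a$. As $\sum_ar_a=n+1$, they are independent by Hermite interpolation. Hence none of the relevant determinants vanishes identically.

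At each place above $2$ or $\infty$, every conjugate of $\xi_\nu$ lies within $O(2^{-\nu})$ of a point of $A$, for the usual absolute value. Therefore
\[
\sum_{a,i}m_S(L_{a,i},P_\nu)\geq(1+\cdots+n)\,2\nu\log2-O(1)=\delta(n+1)h(P_\nu)-O(1).
\]
This proves the second assertion of the theorem.

\subsection{Reduction to a Generic Sequence}\label{ssec:red}

Assume that the first assertion fails. There are countably many hyperplanes over $\kb$. So there is a sequence $\{P_\nu\}$ of points as in the theorem, all satisfying \eqref{main}, that meets each hyperplane finitely often. We pass to subsequences without changing notation. The degree $d\leq\delta$ of $P_\nu$ may be taken constant. Among all such sequences, over $k$ and its finite extensions, we choose one with $d$ minimal, and call its ground field $k$. By Northcott's theorem, $h_\nu:=h(P_\nu)\to\infty$.

We may identify all the groups $\mathrm{Gal}(k(P_\nu)/k)$ with one group $G$ of order $d$. Let $Q_\nu$ be the point with coordinates
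\[
\yy_\nu:=\bigotimes_{\gamma\in G}\gamma\xx_\nu ,
\]
where $\xx_\nu\in k(P_\nu)^{n+1}$ are coordinates of $P_\nu$. Then $k(Q_\nu)=k(P_\nu)$ and $h(Q_\nu)=b\,h_\nu$ with $b:=d$. Moreover,
\begin{equation}\label{perm}
g\yy_\nu=\bigotimes_{\gamma\in G}g\gamma\xx_\nu=T_g\yy_\nu,\qquad g\in G,
\end{equation}
where $T_g$ is a permutation of the tensor factors that does not depend on $\nu$.

Let $Y$ be minimal among the $k$-closed sets containing infinitely many $Q_\nu$, and discard the other terms. Then $Y$ is irreducible over $k$, and each proper $k$-closed subset of $Y$ contains only finitely many $Q_\nu$.

\begin{lemma}\label{lem:geom}
The variety $Y$ is geometrically irreducible.
\end{lemma}

\begin{proof}
Suppose not. Then infinitely many $Q_\nu$ lie on the same geometric component $Y_1$ and on no other. An automorphism of $\kb/k$ that fixes such a point maps $Y_1$ to itself. Hence $k(Q_\nu)$ contains the field of definition $k_1\neq k$ of $Y_1$. Replacing $k$ by $k_1$ lowers $d$ while preserving normality and \eqref{main}. This contradicts the choice of $d$.
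\end{proof}

\subsection{Logarithmic Error Functions}\label{ssec:ler}

Let $k[Y]$ be the homogeneous coordinate ring of $Y$. A nonzero homogeneous $F\in k[Y]$ vanishes at only finitely many $Q_\nu$, and a nonzero $L\in V$ at only finitely many $P_\nu$. By \eqref{fmt} and a diagonal argument, we may assume that the limits
\[
\chi_{v,g}(L):=\lim_{\nu\to\infty}\frac{\lambda_{L,v}(gP_\nu)}{h_\nu},\qquad
\ell_{v,g}(F):=\lim_{\nu\to\infty}\frac{\lambda_{F,v}(gQ_\nu)}{h_\nu}
\]
exist for all such $L$ and $F$ and all $(v,g)\in S\times G$. Since $h_\nu\to\infty$, these functions are filtrations on $V$ and on each $k[Y]_u$, respectively. They are non-negative, and
\begin{equation}\label{add}
\ell_{v,g}(FF')=\ell_{v,g}(F)+\ell_{v,g}(F'),\qquad \ell_{v,g}(F)\leq bd\deg F.
\end{equation}

Put
\begin{equation}\label{sigma}
\sigma:=\max_{0\neq W\subseteq V}\ \frac1{d\dim W}\sum_{v,g}\deg(W,\chi_{v,g}).
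\end{equation}
The maximum exists because the expression takes finitely many values. Let $V'$ be a subspace that attains it. For an independent set $B\subset V$ one has $\sum_{L\in B}\chi_{v,g}(L)\leq\deg(V,\chi_{v,g})$. So \eqref{main} implies
\begin{equation}\label{big}
(n+1)\sigma\geq\delta(n+1)+\epsilon .
\end{equation}
Our aim is to prove that $\sigma\leq d$. If $\dim V'=1$, then $\sigma\leq1$ by \eqref{fmt}. We therefore assume that $\dim V'\geq2$.

Let $R\subseteq k[Y]$ be the graded algebra generated by the linear forms $\bigotimes_\gamma L_\gamma$ with all $L_\gamma\in V'$, and put $H(u):=\dim R_u$. By Lemma~\ref{lem:geom}, $R\otimes\kb$ is a domain. Varying one factor $L_\gamma$ shows that $H(1)\geq2$. Hence $e:=\dim\operatorname{Proj}R\geq1$, and $H(u)$ is asymptotic to a positive multiple of $u^e$.

The next lemma says that the mean error cannot drop when one passes from $V'$ to $R$, whatever relations hold among the conjugates.

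\begin{lemma}\label{lem:low}
For every $u\geq1$,
\[
\frac1d\sum_{v,g}\deg(R_u,\ell_{v,g})\geq b\,\sigma\,uH(u).
\]
\end{lemma}

\begin{proof}
By \eqref{perm},
\[
\ell_{v,g}\Big(\bigotimes_\gamma L_\gamma\Big)=\sum_\gamma\chi_{v,g\gamma}(L_\gamma).
\]
For fixed $\gamma$, the map $(v,g)\mapsto(v,g\gamma)$ permutes $\Omega:=S\times G$. The space $R_u$ is spanned by the image of a multilinear map in $bu$ variables from $V'$. In view of \eqref{add} and \eqref{sigma}, Lemma~\ref{lem:prod} applies with $\mu=d\sigma$ and $s=bu$.
\end{proof}

\subsection{Upper Bound for a Common Minorant}

The arithmetic enters only through filtrations that lie below the errors on all the sheets at once.

\begin{lemma}\label{lem:up}
Let $u\geq1$. Suppose that $\psi_v$, $v\in S$, are filtrations on $R_u$ with $\psi_v\leq\ell_{v,g}+\tau_{v,g}$ for all $v,g$, where the $\tau_{v,g}$ are real numbers. Then
\[
\frac1{H(u)}\sum_{v\in S}\deg(R_u,\psi_v)\leq bu+\frac1d\sum_{v,g}\tau_{v,g}.
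\]
\end{lemma}

\begin{proof}
Put $N:=H(u)\geq2$ and $\overline\psi_v:=\deg(R_u,\psi_v)/N$. Fix a basis $F_1,\ldots,F_N$ of $R_u$ and let $\zz_\nu:=(F_a(\yy_\nu))_a$, which is nonzero for large $\nu$. For $v\in S$, choose a basis $F_{v,1},\ldots,F_{v,N}$ adapted to $\psi_v$. Write $F_{v,a}=L_{v,a}(F_1,\ldots,F_N)$ with linear forms $L_{v,a}$, and set $c_{v,a}:=\overline\psi_v-\psi_v(F_{v,a})$. Then $\sum_ac_{v,a}=0$. For $v\in S$, the hypothesis gives
\[
\log|L_{v,a}(g\zz_\nu)|_v-c_{v,a}h_\nu\leq u\log\|g\yy_\nu\|_v+\big(\tau_{v,g}-\overline\psi_v+o(1)\big)h_\nu .
\]
For $v\notin S$ one has $\log\|g\zz_\nu\|_v\leq u\log\|g\yy_\nu\|_v+C_v$, with almost all $C_v$ zero. Summing, we find that the twisted height \eqref{twist} satisfies
\[
h_t(\zz_\nu)\leq\Big(bu+\frac1d\sum_{v,g}\tau_{v,g}-\sum_v\overline\psi_v+o(1)\Big)t\qquad\text{at } t=h_\nu .
\]
If the lemma were false, Theorem~\ref{thm:abs} would put infinitely many $\zz_\nu$ in one proper subspace defined over $k$. A nonzero element of $R_u$ would then vanish at infinitely many $Q_\nu$, which is impossible.
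\end{proof}

\subsection{Projected Error Function}

Define $\ell_v^\pr:=\min_{g\in G}\ell_{v,g}$. This is a filtration on each $R_u$.

\begin{lemma}\label{lem:pr}
Let $u\geq1$ and $U:=du+e(d-1)$. For every $v\in S$,
\[
\deg(R_U,\ell_v^\pr)\geq d^e\cdot\frac1d\sum_{g\in G}\deg(R_u,\ell_{v,g}).
\]
\end{lemma}

\begin{proof}
Since $Y$ is defined over $k$, it contains the points $gQ_\nu=T_gQ_\nu$. The $k$-closed set $T_g^{-1}Y$ thus contains all $Q_\nu$, hence $Y$. It follows that $F\mapsto F\circ T_g$ is a graded automorphism of $k[Y]$. It preserves $R$, and $\ell_{v,g}(F)=\ell_{v,1}(F\circ T_g)$. Consequently, for each $t>0$, the spaces
\[
A_g:=R_u^{\ell_{v,g}\geq t},\qquad g\in G,
\]
all have the same dimension, say $D(t)$.

The errors are non-negative and satisfy \eqref{add}. So the product of all the $A_g$ with $R_{e(d-1)}$ is contained in $R_U^{\ell_v^\pr\geq t}$. By Lemma~\ref{lem:BM}, the latter space has dimension at least $d^eD(t)$. Integrating over $t>0$ and using \eqref{degint} finishes the proof.
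\end{proof}

\subsection{Conclusion}We combine Lemmas~\ref{lem:low} and~\ref{lem:pr} with Lemma~\ref{lem:up}, applied in degree $U$ to $\psi_v=\ell_v^\pr$ and $\tau_{v,g}=0$. This gives
\[
d^e\,b\,\sigma\,uH(u)\leq\sum_{v\in S}\deg(R_U,\ell_v^\pr)\leq b\,UH(U).
\]
As $u\to\infty$, the ratio $UH(U)/(uH(u))$ tends to $d^{e+1}$. Hence $\sigma\leq d\leq\delta$. This contradicts \eqref{big} and proves Theorem~\ref{thm:1}. \qed

\subsection{Proof of Corollary~\ref{cor:2}}

After taking powers, we may assume that all $F_i$ have the same degree $D$. Let $I$ be a set of $n+1$ indices. The ring $\bigoplus_uk[X]_{uD}$ is a finite graded torsion-free module over the polynomial ring $k[F_i:i\in I]$. So it contains a free submodule of the same rank with homogeneous generators $E_a$.

Put $N:=\dim k[X]_{uD}$. The products $E_a\prod_{i\in I}F_i^{b_i}$ of degree $uD$ form an independent set $B_I$ with $(1+o(1))N$ elements, as $u\to\infty$. By symmetry, the exponents of each $F_i$ add up to $(1+o(1))uN/(n+1)$ over $B_I$. All local proximity functions are bounded below. Hence, on $X$,
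\[
\sum_{F\in B_I}\lambda_{F,v}\geq(1+o(1))\frac{uN}{n+1}\sum_{i\in I}\lambda_{F_i,v}-O(1),
\]
where $O(1)$ may depend on $u$. By the Nullstellensatz, at each point of $X$ at most $n$ of the $\lambda_{F_i,v}$ exceed a fixed constant. We choose $I$ to contain those indices.

A basis of $k[X]_{uD}$ embeds $X$ in $\PP^{N-1}$, with image contained in no hyperplane. The embedding preserves fields of definition and multiplies heights by $uD$, up to $O(1)$. Apply Theorem~\ref{thm:1} to $\LL=\bigcup_IB_I$. Outside a proper closed subset of $X$, we get
\[
\sum_{i=1}^qm_S(F_i,P)\leq(1+o(1))\frac{n+1}{uN}(\delta N+1)\,uD\,h(P)+O(1).
\]
It remains to fix $u$ large and to absorb $O(1)$ by Northcott's theorem. \qed

\section{Proof of Theorem~\ref{thm:2}}

The lower bound was proved in Section~\ref{ssec:opt}. Suppose that the upper bound fails. We repeat Sections~\ref{ssec:red} and~\ref{ssec:ler} without the normality condition, taking $Q_\nu:=P_\nu$ and $b:=1$. The index $g$ now runs over a numbering $1,\ldots,d$ of the conjugates. Instead of \eqref{big} we have
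\begin{equation}\label{big2}
(n+1)\sigma>2\delta n.
\end{equation}
This forces $\sigma>1$, hence $\dim V'\geq2$. The algebra $R$ is now generated by $V'$, so that $1\leq e\leq n$. Lemmas~\ref{lem:geom} and~\ref{lem:up} hold with the same proofs. So does Lemma~\ref{lem:low}, with all the permutations equal to the identity.

What we lose is that the errors on different sheets need not be equally distributed. We shall make up for this with the shifts $\tau_{v,g}$, and for that we need to control the small values of each error function.

\begin{lemma}\label{lem:tail}
Let $\ell$ be one of the $\ell_{v,g}$, and put $\phi_u(t):=\dim R_u^{\ell\geq tu}/H(u)$. As $u\to\infty$, the functions $\phi_u$ converge almost everywhere on $(0,\infty)$ to a function $\phi$. If
\[
\beta:=\int_0^\infty\phi(t)\,dt\qquad\text{and}\qquad q:=\frac{(e+1)\beta}{ed},
\]
then
\[
\int_0^q(1-\phi(t))\,dt\leq\frac q{2d}.
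\]
\end{lemma}

\begin{proof}
Let $\phi:=\limsup_u\phi_u$ and $\underline\phi:=\liminf_u\phi_u$. Both are non-increasing, and they vanish for $t>d$ by \eqref{add}. We claim that
\begin{equation}\label{star}
\underline\phi(s)^{1/e}\geq\frac st\,\phi(t)^{1/e}+1-\frac st\qquad\text{if } 0<s<t \text{ and } \phi(t)>0 .
\end{equation}
Write $H(u)^{1/e}=\kappa u(1+o(1))$. Fix $u$ such that $A:=R_u^{\ell\geq tu}\neq0$ and $s(1+e/u)<t$. For large $U$, put $a:=\lceil sU/(tu)\rceil$ and $U':=U-a(u+e)$. The space $A^aR_{U'}R_{ea}$ is contained in $R_U^{\ell\geq sU}$. Lemma~\ref{lem:BM}, with $a+1$ factors, gives
\[
\big(\phi_U(s)H(U)\big)^{1/e}\geq a\big(\phi_u(t)H(u)\big)^{1/e}+H(U')^{1/e}.
\]
Dividing by $\kappa U$ and letting $U\to\infty$, we get
\[
\underline\phi(s)^{1/e}\geq\frac st\,\phi_u(t)^{1/e}\,\frac{H(u)^{1/e}}{\kappa u}+1-\frac st\Big(1+\frac eu\Big).
\]
Now let $u\to\infty$ along a sequence on which $\phi_u(t)\to\phi(t)$. This proves \eqref{star}.

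In particular, $\underline\phi(s)\geq\phi(t)$ whenever $s<t$. So $\underline\phi=\phi$ at the points of continuity of $\phi$, which gives the first assertion.

The second assertion is trivial if $\beta=0$. Otherwise, let
\[
\phi_0(t):=\max\Big\{0,\,1-\frac t{(e+1)\beta}\Big\}^e ,
\]
whose integral over $(0,\infty)$ is also $\beta$. If $\phi(t)>\phi_0(t)$ for some $t$, then \eqref{star} shows that $\phi\geq\phi_0$ on $(0,t)$. Thus $\phi-\phi_0$ is non-negative up to some point and non-positive after it. Its total integral is zero, so its integral over $(0,q)$ is non-negative. Therefore
\[
\int_0^q(1-\phi)\leq\int_0^q(1-\phi_0)\leq\int_0^q\frac{et\,dt}{(e+1)\beta}=\frac q{2d}. \qedhere
\]
\end{proof}

Denote by $\phi_{u,v,g}$, $\beta_{v,g}$ and $q_{v,g}$ the quantities that Lemma~\ref{lem:tail} attaches to $\ell_{v,g}$. By \eqref{degint} and dominated convergence, $\deg(R_u,\ell_{v,g})/(uH(u))\to\beta_{v,g}$. So Lemma~\ref{lem:low} yields
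\begin{equation}\label{sumq}
\sum_{v,g}q_{v,g}=\frac{e+1}{ed}\sum_{v,g}\beta_{v,g}\geq\frac{e+1}e\,\sigma .
\end{equation}

On $R_u\setminus\{0\}$, consider the shifted projection
\[
\psi_v:=\min\Big\{0,\ \min_g\,(\ell_{v,g}-uq_{v,g})\Big\}.
\]
For $t>0$, the space $R_u^{\psi_v\geq-tu}$ is the intersection over $g$ of the spaces $R_u^{\ell_{v,g}\geq(q_{v,g}-t)u}$. Its codimension is at most the sum of their codimensions. By \eqref{degint} and Lemma~\ref{lem:tail},
\[
\frac{\deg(R_u,\psi_v)}{uH(u)}\geq-\sum_g\int_0^{q_{v,g}}(1-\phi_{u,v,g})\geq-\frac1{2d}\sum_gq_{v,g}-o(1).
\]
On the other hand, Lemma~\ref{lem:up} with $\tau_{v,g}=-uq_{v,g}$ gives
\[
\sum_{v\in S}\frac{\deg(R_u,\psi_v)}{uH(u)}\leq1-\frac1d\sum_{v,g}q_{v,g}.
\]
Letting $u\to\infty$, we obtain $\sum_{v,g}q_{v,g}\leq2d$. Together with \eqref{sumq}, this shows that
\[
\sigma\leq\frac{2de}{e+1}\leq\frac{2\delta n}{n+1},
\]
contrary to \eqref{big2}. \qed

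\appendix

\section{Filtrations and Twisted Heights}\label{app}

\subsection{Two Filtrations}

Let $W$ be a finite-dimensional vector space over $k$. A \emph{filtration} on $W$ is a function $\chi:W\to(-\infty,+\infty]$ that is infinite only at $0$, is invariant under multiplication by $k^*$, and satisfies $\chi(f+f')\geq\min\{\chi(f),\chi(f')\}$. The sets $W^{\chi\geq t}:=\{f:\chi(f)\geq t\}$ are subspaces, and $\chi$ takes finitely many values.

A basis $(f_a)$ is \emph{adapted} to $\chi$ if every $W^{\chi\geq t}$ is spanned by the basis vectors it contains. In that case $\chi(f)$ is the least value of $\chi(f_a)$ among the $f_a$ occurring in $f$. We put $\deg(W,\chi):=\sum_a\chi(f_a)$. For any $t_0\leq\min\chi$,
\begin{equation}\label{degint}
\deg(W,\chi)=t_0\dim W+\int_{t_0}^\infty\dim W^{\chi\geq t}\,dt .
\end{equation}
The sum of the values of $\chi$ on an arbitrary basis is at most $\deg(W,\chi)$. For a subspace $W'$, the symbol $\deg(W',\chi)$ refers to the restriction of $\chi$.

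\begin{lemma}\label{lem:two}
Any two filtrations $\chi,\chi'$ on $W$ have a common adapted basis.
\end{lemma}

\begin{proof}
Each quotient $W^{\chi\geq s}/W^{\chi>s}$ is filtered by the images of the spaces $W^{\chi\geq s}\cap W^{\chi'\geq t}$. Choose an adapted basis of each quotient, and lift each of its vectors so that $\chi'$ is as large as possible. The lifts form a basis adapted to $\chi$. The number of them in $W^{\chi'\geq t}$ is the sum over $s$ of the dimensions of the above images, which is $\dim W^{\chi'\geq t}$. So the basis is adapted to $\chi'$ as well.
\end{proof}

Given such a basis, let $\chi\oplus\chi'$ be the filtration to which it is adapted, with values $\chi(f_a)+\chi'(f_a)$. This is the least filtration that is pointwise at least $\chi+\chi'$, so it does not depend on the basis. Clearly,
\begin{equation}\label{degadd}
\deg(W,\chi\oplus\chi')=\deg(W,\chi)+\deg(W,\chi').
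\end{equation}

\subsection{Mean Values on Products}

\begin{lemma}\label{lem:prod}
Let $\Omega$ be a finite set and $(\chi_\omega)_{\omega\in\Omega}$ filtrations on a space $V'\neq0$. Suppose that
\[
\sum_\omega\deg(V'',\chi_\omega)\leq\mu\dim V''
\]
for all subspaces $V''\subseteq V'$, with equality for $V''=V'$. Let $\pi:(V')^s\to W$ be a multilinear map whose image spans $W$, and let $\rho_1,\ldots,\rho_s$ be permutations of $\Omega$. If $(\ell_\omega)_{\omega\in\Omega}$ are filtrations on $W$ such that
\[
\ell_\omega\big(\pi(L_1,\ldots,L_s)\big)\geq\sum_{i=1}^s\chi_{\rho_i\omega}(L_i),
\]
then $\sum_\omega\deg(W,\ell_\omega)\geq s\mu\dim W$.
\end{lemma}

\begin{proof}
Put $\overline\mu:=\mu/\#\Omega$. For words $\ww$ in the alphabet $\Omega$, define $\chi_{\ww\omega}:=\chi_\ww\oplus\chi_\omega$ and $\ell_{\ww\omega}:=\ell_\ww\oplus\ell_\omega$. The empty word corresponds to the filtration equal to $0$ on all nonzero vectors. Let $\mathbb E$ denote the average over the words of length $r$. We first show that
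\begin{equation}\label{walk}
\mathbb E\min\chi_\ww\geq r\overline\mu-O(\sqrt r).
\end{equation}

For $\ww$ of length $r$, set $\mathcal E(\ww):=\sum_a(\chi_\ww(f_a)-r\overline\mu)^2$, where $(f_a)$ is any basis adapted to $\chi_\ww$. Given $\omega$, choose the basis adapted to $\chi_\omega$ too. Then
\[
\mathcal E(\ww\omega)\leq\mathcal E(\ww)+2X_\omega+C,\qquad
X_\omega:=\sum_a\big(\chi_\ww(f_a)-r\overline\mu\big)\big(\chi_\omega(f_a)-\overline\mu\big),
\]
where $C$ does not depend on $\ww$ or $\omega$. Write $t_0:=\min\chi_\ww$ and $V_t:=(V')^{\chi_\ww\geq t}$. The space $V_t$ does not depend on $\omega$, and the $f_a$ it contains form a basis of it adapted to $\chi_\omega$. Hence
\[
X_\omega=(t_0-r\overline\mu)\big(\deg(V',\chi_\omega)-\overline\mu\dim V'\big)+\int_{t_0}^\infty\big(\deg(V_t,\chi_\omega)-\overline\mu\dim V_t\big)dt .
\]
When we sum over $\omega$, the first term vanishes and the second is non-positive. By induction, $\mathbb E\,\mathcal E(\ww)\leq Cr$. The Cauchy--Schwarz inequality now gives \eqref{walk}.

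Next, we claim that
\[
\ell_\ww\big(\pi(L_1,\ldots,L_s)\big)\geq\sum_{i=1}^s\chi_{\rho_i\ww}(L_i),
\]
where $\rho_i$ acts letter by letter. Assume this for $\ww$. Expand each $L_i$ in a basis adapted to both $\chi_{\rho_i\ww}$ and $\chi_{\rho_i\omega}$. Every vector $f_i$ that occurs satisfies
\[
\chi_{\rho_i\ww}(f_i)+\chi_{\rho_i\omega}(f_i)\geq\chi_{\rho_i(\ww\omega)}(L_i).
\]
So on each term $\pi(f_1,\ldots,f_s)$ of the expansion we have
\[
\ell_{\ww\omega}\geq\ell_\ww+\ell_\omega\geq\sum_i\chi_{\rho_i(\ww\omega)}(L_i).
\]
The claim for $\ww\omega$ follows.

Since the image of $\pi$ spans $W$, the claim implies that
\[
\deg(W,\ell_\ww)\geq\dim W\sum_i\min\chi_{\rho_i\ww}.
\]
Each $\rho_i$ permutes the words of length $r$. Averaging and using \eqref{degadd} and \eqref{walk}, we get
\[
\frac r{\#\Omega}\sum_\omega\deg(W,\ell_\omega)\geq s\big(r\overline\mu-O(\sqrt r)\big)\dim W .
\]
Divide by $r$ and let $r\to\infty$.
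\end{proof}

\subsection{Dimension of Products}

A product of subspaces of a ring means the span of the products of their elements.

\begin{lemma}\label{lem:BM}
Let $R$ be a finitely generated graded $k$-algebra, generated in degree one. Assume that $R\otimes\kb$ is a domain and that $e:=\dim\operatorname{Proj}R\geq1$. For nonzero subspaces $A_i\subseteq R_{u_i}$, $1\leq i\leq s$,
\[
\dim\big(A_1\cdots A_sR_{e(s-1)}\big)^{1/e}\geq\sum_{i=1}^s(\dim A_i)^{1/e}.
\]
\end{lemma}

\begin{proof}
We may extend scalars to $\kb$. Choose a smooth point of $\operatorname{Proj}R$. Choose $l_0,\ldots,l_e\in R_1$ such that $l_0$ does not vanish there and $l_1/l_0,\ldots,l_e/l_0$ are local coordinates centered there. For nonzero $F\in R_u$, let $o(F)\in\Z^e$ be the lexicographically least exponent in the Taylor series of $F/l_0^u$.

Then $o(FF')=o(F)+o(F')$. On the nonzero elements of a subspace $A\subseteq R_u$, the function $o$ takes exactly $\dim A$ values; call their set $o(A)$. Monomials in the $l_i$ show that $o(R_{e(s-1)})$ contains $\{0,\ldots,s-1\}^e$.

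The compact set $K_i:=o(A_i)+[0,1]^e$ has volume $\dim A_i$. Moreover,
\[
K_1+\cdots+K_s=\sum_io(A_i)+[0,s]^e\subseteq o\big(A_1\cdots A_sR_{e(s-1)}\big)+[0,1]^e .
\]
The lemma follows from the Brunn--Minkowski inequality for compact sets.
\end{proof}

\subsection{Absolute Subspace Theorem}

Let $N\geq2$. For $v\in S$, let $L_{v,1},\ldots,L_{v,N}$ be independent linear forms in $N$ variables over $k$, and let $c_{v,1},\ldots,c_{v,N}$ be real numbers with sum zero. For $v\notin S$, let the $L_{v,a}$ be the coordinates and put $c_{v,a}=0$. Let $\zz\neq0$ have coordinates in an extension of $k$ of degree $d$, and let $\zz_1,\ldots,\zz_d$ be its images under the $k$-embeddings of that field in $\kb$. The logarithmic twisted height of $\zz$ is
\begin{equation}\label{twist}
h_t(\zz):=\frac1d\sum_v\sum_{j=1}^d\max_a\big(\log|L_{v,a}(\zz_j)|_v-c_{v,a}t\big),\qquad t>0.
\end{equation}
The following is the qualitative form of the parametric theorem of Evertse and Schlickewei \cite{ES}; see also \cite[Section~2]{EF13}. Their parameter is $Q=\exp t$, and their normalization of the $c_{v,a}$ is achieved by rescaling $t$.

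\begin{theorem}\label{thm:abs}
For every $\eta>0$ there exist $t_0$ and finitely many proper subspaces of $\kb^{\,N}$, defined over $k$, whose union contains every nonzero $\zz\in\kb^{\,N}$ such that $h_t(\zz)\leq-\eta t$ for some $t\geq t_0$.
\end{theorem}

\begin{thebibliography}{99}

\bibitem{BSY} L. Baratchart, H. Stahl and M. Yattselev, \emph{$n$-th root optimal rational approximants to functions with polar singular set}, arXiv:2405.16308.

\bibitem{BC} S. Boucksom and H. Chen, \emph{Okounkov bodies of filtered linear series}, Compos. Math. 147 (2011), 1205--1229.

\bibitem{Cor} C. Cornut, \emph{On Harder--Narasimhan filtrations and their compatibility with tensor products}, arXiv:1703.08047.

\bibitem{CZ} P. Corvaja and U. Zannier, \emph{On integral points on surfaces}, Ann. of Math. 160 (2004), 705--726.

\bibitem{EF08} J.-H. Evertse and R. G. Ferretti, \emph{A generalization of the Subspace Theorem with polynomials of higher degree}, in: Diophantine Approximation, Dev. Math. 16, Springer, 2008, 175--198.

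\bibitem{EF13} J.-H. Evertse and R. G. Ferretti, \emph{A further improvement of the Quantitative Subspace Theorem}, Ann. of Math. 177 (2013), 513--590.

\bibitem{ES} J.-H. Evertse and H. P. Schlickewei, \emph{A quantitative version of the Absolute Subspace Theorem}, J. Reine Angew. Math. 548 (2002), 21--127.

\bibitem{FW} G. Faltings and G. W\"ustholz, \emph{Diophantine approximations on projective spaces}, Invent. Math. 116 (1994), 109--138.

\bibitem{HL} G. Heier and A. Levin, \emph{A Schmidt--Nochka theorem for closed subschemes in subgeneral position}, arXiv:2308.11460.

\bibitem{KK} K. Kaveh and A. G. Khovanskii, \emph{Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. 176 (2012), 925--978.

\bibitem{Lev} A. Levin, \emph{On the Schmidt subspace theorem for algebraic points}, Duke Math. J. 163 (2014), 2841--2885; arXiv:1210.2983.

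\bibitem{RW} M. Ru and P.-M. Wong, \emph{Integral points of $\PP^n-\{2n+1$ hyperplanes in general position$\}$}, Invent. Math. 106 (1991), 195--216.

\bibitem{Schl} H. P. Schlickewei, \emph{Approximation of algebraic numbers}, in: Diophantine Approximation (Cetraro, 2000), Lecture Notes in Math. 1819, Springer, 2003, 107--170.

\bibitem{Sch70} W. M. Schmidt, \emph{Simultaneous approximation to algebraic numbers by rationals}, Acta Math. 125 (1970), 189--201.

\bibitem{Sch72} W. M. Schmidt, \emph{Norm form equations}, Ann. of Math. 96 (1972), 526--551.

\bibitem{Tot} B. Totaro, \emph{Tensor products of semistables are semistable}, in: Geometry and Analysis on Complex Manifolds, World Scientific, 1994, 242--250.

\bibitem{Wir} E. Wirsing, \emph{On approximations of algebraic numbers by algebraic numbers of bounded degree}, Proc. Sympos. Pure Math. 20, Amer. Math. Soc., 1971, 213--247.

\bibitem{Zhao} G. Zhao, \emph{A generalized Schmidt's subspace theorem for algebraic points of bounded degree}, arXiv:2502.08049.

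\end{thebibliography}

\end{document}
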